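\documentclass[12pt,oneside]{amsart}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\g{\mathsf{g}}
\def\ng{\widetilde{\mathsf{g}}}
\def\eg{\widehat{\mathsf{g}}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\F{\mathcal{F}}
\def\W{\mathcal{W}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}

\title{Approximation schemes for the genus of minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the genus of a graph with an excluded minor can be approximated with arbitrarily small relative error. Given a $K_h$-minor-free graph $G$ of order $n$ and $\varepsilon>0$, our main algorithm embeds $G$ in an orientable surface of genus at most $(1+\varepsilon)\g(G)$ in time $n^{O(h^7\varepsilon^{-3}\log^5n)}$. For the non-orientable genus and the Euler genus we obtain the same ratio in polynomial time, for all fixed $h$ and $\varepsilon$. Both algorithms are deterministic. They need no bound on the degrees and no lower bound on the density, so they apply when Euler's formula gives no information. Computing the genus exactly is NP-hard already for apex graphs.

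The algorithms rest on a structural result that holds for all graphs: after a reduction that preserves the genus, any two embeddings of Euler genus at most $\gamma$ share all but $O(\gamma)$ of their faces.
\end{abstract}

\maketitle

\section{Genus of minor-free graphs --- Overview}

\subsection{The genus problem for sparse graphs}

We write $\g(G)$ for the genus of a graph $G$, $\ng(G)$ for its non-orientable genus, and $\eg(G)=\min\{2\g(G),\ng(G)\}$ for its Euler genus. Thomassen \cite{Th} proved that computing the genus is NP-hard. For each fixed surface, Mohar \cite{Mo99} gave a linear-time algorithm that finds an embedding if there is one.

The known approximation guarantees are weak. Chekuri and Sidiropoulos \cite{CS} embed a graph of maximum degree $\Delta$ and genus $g$ in a surface of genus $(\Delta g\log n)^{O(1)}$. For the Euler genus, Kawarabayashi and Sidiropoulos \cite{KS} obtain the bound $O(\eg^{256}\log^{189}n)$ with no assumption on the degrees.

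Jing and Mohar \cite{JM} reached the ratio $1+\varepsilon$ for dense graphs. They divide the general problem into four ranges of density, and single out the \emph{spherical} range, where the average degree is at most $6$, as the main open case. They also record Mohar's conjecture that the genus of cubic graphs is APX-hard. In the spherical range the genus may be tiny compared with the number of edges. Thus one cannot afford to neglect a small fraction of the edges, as one can in a dense graph.

The basic test case in this range is the class of \emph{apex graphs}, which are planar after the deletion of one vertex. Mohar \cite{Mo01} proved that their genus is NP-hard to compute, and approximated it within a constant factor when the planar part is $3$-connected. For graphs with $k$ apex vertices, the main technical theorem of \cite{KS} gives an embedding of Euler genus $O(\eg^{25}k^{21})$. We know of no earlier approximation scheme for apex graphs, and of no constant-factor approximation for general minor-closed classes.

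\subsection{Our results}

We consider the following problem.

\begin{quote}
{\sc Approximate Genus Minor-Free}.\\
\emph{Input:} An integer $h$, a $K_h$-minor-free graph $G$ of order $n$, and $\varepsilon\in(0,1)$.\\
\emph{Output:} An orientable embedding of $G$ of genus at most $(1+\varepsilon)\g(G)$.
\end{quote}

\begin{theorem}\label{thm:main}
{\sc Approximate Genus Minor-Free} can be solved deterministically in time $n^{O(h^7\varepsilon^{-3}\log^5n)}$.
\end{theorem}

This is a quasi-polynomial-time approximation scheme on every proper minor-closed class. It remains one when $h$ is polylogarithmic in $n$. Hence the genus is not APX-hard on any such class, unless all of NP can be solved in quasi-polynomial time. In particular, a proof of Mohar's conjecture will have to use graphs with large clique minors.

When the surface need not be orientable, polynomial time suffices.

\begin{theorem}\label{thm:ptas}
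For all fixed $h$ and $\varepsilon>0$, there is a deterministic polynomial-time algorithm that embeds a given $K_h$-minor-free graph $G$ in a surface of Euler genus at most $(1+\varepsilon)\eg(G)$. The same holds for non-orientable surfaces and $\ng(G)$.
\end{theorem}

We do not know whether the time in Theorem \ref{thm:main} can be made polynomial. Two global effects make the orientable case harder. First, a graph of Euler genus $1$ can have arbitrarily large genus \cite{FHRR}, because its planar parts cannot be oriented consistently. Second, when two graphs are glued at three vertices, the genus can be far below the sum of their genera \cite{Ar}. So even a small separator does not split the problem.

Both theorems depend on the following result, in which no minor is excluded. \emph{Reduced} graphs are defined in Section \ref{sec:reduced}, where we show that it suffices to consider them.

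\begin{theorem}\label{thm:flex}
Let $\Pi$ and $\Pi'$ be embeddings of a reduced graph, both of Euler genus at most $\gamma$. Then all but $O(\gamma)$ faces of $\Pi$ are faces of $\Pi'$.
\end{theorem}

Mohar and Robertson \cite{MR} studied the related question of how polyhedral embeddings in a fixed surface can differ. Our proof bounds the rank of an intersection matrix, an idea that goes back to \cite{Mo89}.

\subsection{Overview of the algorithms}

Both algorithms have the same outline.

\medskip
{\sc Phase 0.} Replace the input by reduced graphs. Take any embedding $\Pi$ of each.

{\sc Phase 1.} Search for a family of closed walks that yields an embedding with more faces than $\Pi$. Replace $\Pi$ and repeat until the search fails.

{\sc Phase 2.} Undo the reductions.
\medskip

For Theorem \ref{thm:ptas}, the search tries all changes of bounded size. As in \cite{CH,MuR,CG}, it is analysed by dividing the difference between a local and a global optimum into small groups.

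For Theorem \ref{thm:main}, the search is recursive. By Theorem \ref{thm:flex}, an optimal embedding differs from $\Pi$ in few places. We split the graph by a separator with three parts $T,W,Z$. The set $T$ may be very large, but it consists of a few paths that avoid almost all the differences, so we can guess the optimal embedding along it. The set $Z$ is so small that the faces crossing it may be given up. The set $W$ consists of a few vertices, through which many faces may cross. For these we only record how many walks join each pair of them.

\section{Preliminaries}

\subsection{Minimum genus embeddings}

Graphs may have parallel edges but no loops. Embeddings are $2$-cell unless stated otherwise, and a face is identified with its facial walk, up to reversal. An embedding $\Pi$ of a connected graph with $f(\Pi)$ faces has Euler genus $\gamma(\Pi)=2-|V|+|E|-f(\Pi)$.

We treat two \emph{modes} together. In the \emph{orientable mode} all surfaces are orientable and $\opt(G)=2\g(G)$. In the \emph{free mode} all surfaces are allowed and $\opt(G)=\eg(G)$. In both modes, $\opt$ is minor-monotone and additive over components and blocks, and identifying two vertices raises it by at most $2$. Also $\eg\le\ng\le\eg+1$. See \cite{MT} for these facts.

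\subsection{Packings and blossoms}

Give every edge two \emph{lanes}. In the orientable mode the lanes have opposite directions, which walks must respect. A \emph{packing} is a family of closed and open walks that uses every lane at most once. A \emph{corner} at $v$ is a passage of a walk through $v$. The \emph{link} of $v$ is the multigraph whose nodes are the edges at $v$, and in which each corner at $v$ joins the two edges it uses. Its degrees are at most $2$. A \emph{blossom} is a cycle of a link that misses some node of that link. Building embeddings from walks with few blossoms is the method of \cite{AG,RT,JM}.

\begin{lemma}\label{lem:blossom}
From a packing with $f$ closed walks and $b$ blossoms in a connected graph, one can compute an embedding with at least $f-b$ faces.
\end{lemma}

\begin{proof}
Drop the open walks and one walk from each blossom. Every link is now a spanning cycle or a union of paths. Pair the free ends of lanes so that every link becomes a spanning cycle, pairing incoming with outgoing lanes in the orientable mode. Attach a disc to each resulting closed walk.
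\end{proof}

The \emph{type} of an open walk is the pair of its ends, ordered in the orientable mode.

\begin{lemma}\label{lem:assembly}
Suppose that some open walks of a packing, each with distinct ends and of $q$ types in total, can be concatenated into $f$ closed walks. Then they can be concatenated into $f$ closed walks so that at most $4q$ link cycles contain a new corner. The second concatenation can be computed from the first in polynomial time.
\end{lemma}

\begin{proof}
Regard the given closed walks as cyclic sequences of slots, each with a type. Fill the slots one at a time. Placing a walk creates at most one corner at each of its two ends. Such a corner extends a path of the link, and it closes a cycle only if the placed walk occupies the other free end of this path. So at most two candidates for the slot close a cycle. We can avoid them except in the last two slots of each type, and each of those slots closes at most two cycles.
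\end{proof}

\subsection{Embedding tests and separators}

Besides the algorithm of \cite{Mo99}, we use the following results.

\begin{theorem}[\cite{CM}]\label{thm:complex}
For every fixed $2$-dimensional simplicial complex, one can decide in polynomial time whether a graph embeds in it, and find an embedding if it does.
\end{theorem}

\begin{theorem}[\cite{Lee,KL}]\label{thm:rig}
An intersection graph of connected subgraphs of a $K_h$-minor-free graph, with $m$ edges, has a set of $O_h(\sqrt m)$ nodes whose deletion leaves no component with more than two thirds of the nodes.
\end{theorem}

A graph has \emph{treedepth} at most $\tau$ if there is a rooted forest on its vertices, with at most $\tau$ vertices on each root path, such that the ends of every edge lie on a common root path.

\begin{theorem}[\cite{DS}]\label{thm:td}
For all $h$ and $\delta>0$ there is $\tau$ with the following property. Every $K_h$-minor-free graph with non-negative vertex weights has a vertex set, carrying at most a $\delta$ fraction of the weight, whose deletion leaves treedepth at most $\tau$.
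\end{theorem}

\subsection{Notation}

An edge set $P$ is identified with the subgraph it forms. Its \emph{boundary} $\partial P$ is the set of vertices incident both with an edge in $P$ and with an edge outside $P$. A vertex set is \emph{connected} if it induces a connected graph. Constants in $O(\cdot)$ are absolute unless a subscript says otherwise.

\section{Embeddings of reduced graphs}

\subsection{Reduced graphs}\label{sec:reduced}

A \emph{nest of length} $\ell$ is a sequence of non-empty edge sets $P_1\supseteq\dots\supseteq P_\ell$ such that $P_1$ is planar, $|\partial P_i|\le4$, and $|\partial P_i\cap\partial P_{i+1}|\le1$ for all $i$. Let $\ell$ be the absolute constant chosen in the next proof. A graph is \emph{reduced} if it is $2$-connected and non-planar, and satisfies the following conditions.
\begin{itemize}
\item[(R1)] There is no set $P$ of at least two edges with $\partial P=\{u,v\}$ and $P+uv$ planar.
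\item[(R2)] There is no nest of length $\ell$.
\end{itemize}
By (R1), a reduced graph is simple and has minimum degree at least $3$. We remove nests by a pumping argument of the kind used to bound the size of excluded minors \cite{La}.

\begin{lemma}\label{lem:reduce}
Given $G$, one can compute in polynomial time reduced minors $G_1,\dots,G_p$ of $G$ with $\sum\opt(G_i)=\opt(G)$. From embeddings $\Pi_i$ of the graphs $G_i$, one can compute in polynomial time an embedding of $G$ of Euler genus at most $\sum\gamma(\Pi_i)$.
\end{lemma}

\begin{proof}
Split $G$ into blocks and discard the planar ones. Suppose that a block $G$ is not reduced. It suffices to find a proper minor $G'$ whose embeddings can be converted into embeddings of $G$ with no larger Euler genus, and then to repeat. If (R1) fails, replace $P$ by the edge $uv$. This case is detected by testing the bridges of every pair of vertices. So assume (R1).

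A planar set $P$ with $|\partial P|\le4$ is a union of bridges of $\partial P$. It contains at most two bridges with any given three attachments, since it has no $K_{3,3}$ minor. By (R1), it contains at most one bridge attached exactly to a given pair. So there are polynomially many such sets, and we can find a nest $P_1\supseteq\dots\supseteq P_\ell$.

Write $\ell=(2m)^3+1$, with $m$ chosen below. For an interval $[i,j]$, let $\kappa$ be the minimum of $|\partial Q|$ over all $P_i\supseteq Q\supseteq P_j$. Then $\kappa\in\{2,3,4\}$, and $\kappa$ does not decrease when we pass to a subinterval. Hence some interval $[i,j]$ splits into $2m$ consecutive subintervals, all having the same value $\kappa=s$ as $[i,j]$. Take a minimizer in every second subinterval. This gives sets $Q_1\supsetneq\dots\supsetneq Q_m$ with boundaries of size $s$, any two of which share at most one vertex. By Menger's theorem there are $s$ disjoint paths from $V(E\setminus P_i)$ to $V(P_j)$. Each meets each $\partial Q_a$ exactly once. We use the paths to label the vertices of every $\partial Q_a$ by $1,\dots,s$.

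A \emph{frame} is a compact surface with at most $4$ components, total Euler genus at most $13$, and at most $10$ boundary circles, on which at most $18$ boundary points carry labels from $1,\dots,s$. We say that $Q_a$ \emph{fits} in a frame if it embeds in the space obtained by identifying points with equal labels, with each labelled vertex at the point with its label.

Theorem \ref{thm:complex} tests this and finds the embedding. To fix the labelled vertices, attach large complete graphs of distinct constant orders to them, and attach the same graphs to the labelled points. A complete graph has no cut point and a large one does not embed in the frame, even after the identifications. So, starting from the largest, each must be mapped onto its own copy.

There are finitely many frames up to homeomorphism. Thus, if $m$ is a large enough constant, we find $a$ and $b\ge a+5$ such that $Q_a$ and $Q_b$ fit in the same frames. Put $C=E\setminus Q_a$. Let $G'$ be the union of $C$, $Q_b$, and the $s$ \emph{linking paths} from $\partial Q_a$ to $\partial Q_b$. Since $|Q_a\setminus Q_b|\ge5$ and $G$ has no vertex of degree $2$, we have $G'\ne G$. At most one linking path is a single vertex. If there is one, call it $y$.

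Consider an embedding of $G'$, not necessarily $2$-cell, in a connected surface of Euler genus $\gamma$. Let $N$ be a regular neighbourhood of $C$. It has $c\le4$ components. Let the components of its complement have Euler genera $\gamma_i$ and $b_i$ boundary circles, and put $x=\sum(\gamma_i+2b_i-2)$. By Euler's formula, capping the boundary of $N$ by discs embeds $C$ with total Euler genus $\gamma+2(c-1)-x$. If $x\ge14$, this is at most $\gamma-8$. We then add the planar graph $Q_a$ by at most four vertex identifications, and we are done.

Suppose that $x\le13$. As $G$ is $2$-connected, every component of $Q_b-y$ meets a non-trivial linking path. So the part of $G'$ outside $N$ lies in at most four components of the complement. Their union $\Omega$ has at most $10$ boundary circles. Label the points at which the non-trivial linking paths enter $\Omega$. These points cut the boundary into at most $14$ arcs and circles. The edges of $Q_b$ at $y$ that enter through the same arc or circle can be slid along it to a single point, to which we give the label of $y$. Now $\Omega$ is a frame, and contracting the linking paths shows that $Q_b$ fits in it. Hence $Q_a$ fits as well. Extend its edges from the labelled points through $N$, parallel to the old edges. This embeds $G$ in the same surface.
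\end{proof}

\subsection{Short curves}

Fix an embedding $\Pi$ of a reduced graph $G$ in a surface $\Sigma$ of Euler genus at most $\gamma$. Note that $\gamma\ge1$. The \emph{radial graph} $R$ is drawn in $\Sigma$. Its \emph{nodes} are the vertices and the faces of $\Pi$, and it has an edge for every corner. Each face of $R$ contains exactly one edge of $G$.

A path in $R$ is \emph{short} if it contains at most two vertices of $G$. A cycle is \emph{short} if it contains at most two vertices of $G$ and does not bound a face of $R$. By $2$-connectivity and (R1), no short cycle bounds a disc. In particular, no $2$-cycle does. So Euler's formula gives
\begin{equation}\label{eq:euler}
|E(R')|\le2|V(R')|+2\gamma\qquad\text{for every subgraph $R'$ of $R$.}
\end{equation}
For a set $N$ of nodes, let $\cl(N)$ consist of $N$, the nodes of all short cycles, and the nodes of all short paths with both ends in $N$.

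\begin{lemma}\label{lem:closure}
$|\cl(N)|=O(|N|+\gamma)$.
\end{lemma}

\begin{proof}
An \emph{$N$-curve} is a short path that has an inner node and meets $N$ exactly in its ends, or a short cycle with at most one node in $N$. It is \emph{free} if it misses $N$. We claim that a family of $N$-curves that are pairwise disjoint outside $N$ has $O(|N|+\gamma)$ members. We may assume that it has at least two.

Delete $N$ and the curves from $\Sigma$. For a resulting region $\Omega$, let $l(\Omega)$ be the number of sides of non-free curves on its boundary, and put $e(\Omega)=l(\Omega)/2-\chi(\Omega)$. Euler's formula gives $\sum e(\Omega)\le|N|+\gamma-2$. Since no short cycle bounds a disc, every $e(\Omega)$ is non-negative. If $e(\Omega)>0$, then $\Omega$ is incident with at most $2e(\Omega)+4\le10e(\Omega)$ curves. If $e(\Omega)=0$, then $\Omega$ is a disc between two curves with the same ends, an annulus between two free cycles, or a M\"obius band. There are at most $\gamma$ M\"obius bands and at most $\gamma$ one-sided free cycles.

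Call $\Omega$ \emph{thin} if it is such a disc, or such an annulus between two-sided cycles. All but $O(|N|+\gamma)$ curves have a thin region on each side. The thin regions arrange the curves in chains, and a chain that closes up fills $\Sigma$. So, if the claim fails, there are distinct curves $C_1,\dots,C_{2\ell}$ with a thin region between any two consecutive ones.

For $1\le i\le\ell$, let $P_i$ be the set of edges of $G$ between $C_i$ and $C_{2\ell+1-i}$. The set $P_1$ lies in an annulus, a disc, or a disc with two boundary points identified, so it is planar. Also $|\partial P_i|\le4$, and $\partial P_i\cap\partial P_{i+1}$ consists of common ends of the curves. If the ends are two distinct vertices of $G$, then $P_1$ violates (R1). Otherwise the sets $P_i$ violate (R2). This proves the claim.

Now add to $N$ the nodes of a maximal such family, and do this four times in all. Consider a short cycle, or a short path with ends in $N$. As long as it has a node outside the current set, it contains a curve for that set, and so one of its nodes is added in the next round. After four rounds all its nodes have been added.
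\end{proof}

Lemma \ref{lem:closure} and (\ref{eq:euler}) give the following.

\begin{corollary}\label{cor:two}
Let $N$ be a set of vertices or a set of faces. Then $O(|N|+\gamma)$ nodes of $R$ are joined to $N$ by at least two edges, and the number of these edges is also $O(|N|+\gamma)$.
\end{corollary}

\subsection{Common faces of two embeddings}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
Let $\B$ be the set of faces of $\Pi$ that are not faces of $\Pi'$. Let $I$ be the subgraph of $R$ formed by the corners of $\B$ at those vertices that have at least two such corners. By Corollary \ref{cor:two}, $I$ has $O(|\B|+\gamma)$ edges.

Let $\Delta$ be a large constant. A face of $I$ is \emph{heavy} if its degree in $I$ exceeds $\Delta$. A vertex of $I$ is \emph{heavy} if its degree in $I$ exceeds $\Delta$, or it has two corners in heavy faces, or it has two corners in one face. All other nodes of $I$ are \emph{light}. By Lemma \ref{lem:closure}, the set $H$ of heavy nodes satisfies
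\begin{equation}\label{eq:H}
|\cl(H)|=O(|\B|/\Delta+\gamma).
\end{equation}

We draw the faces of $\Pi$ as closed curves in the surface of $\Pi'$. Thicken the vertices to discs and the edges to bands. Assign the two traversals of each edge to the two sides of its band, and draw each corner as a chord in its vertex disc. Choose the assignment so that every common face follows its own boundary in $\Pi'$. Subject to this, minimize the number of crossing pairs of chords at light vertices.

Exchanging the sides of an edge $uv$ changes whether the two chords at that edge cross, both at $u$ and at $v$, and changes no other crossing. Chords of common faces cross nothing. So minimality gives:
\begin{itemize}
\item[$(*)$] If the two chords at an edge $uv$ cross at a light vertex $v$, then $u$ is light and the two chords at this edge do not cross at $u$.
\end{itemize}

A chord is \emph{skew} if it does not follow a corner of $\Pi'$, that is, if it does not join neighbouring sides of consecutive bands. Every face in $\B$ has a skew chord, and only skew chords cross. Conversely, every skew chord crosses another chord. To see this, note that the chords at a vertex join the bands into a single cycle. A chord that crosses nothing has an even number of band sides on each side of it. Hence the sides on one side of it make up whole bands, and these are joined only to each other. So there are none, and the chord is not skew. In particular, skew chords are edges of $I$.

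Write $F\cdot F'$ for the mod $2$ intersection number of two curves. The matrix of these numbers has rank at most $\gamma$. Let $F\in\B\setminus\cl(H)$. Then $F$ is light, lies on no short cycle, and has at most one corner at heavy vertices. Suppose that $F$ has a skew chord at a light vertex. We claim that $F$ has a \emph{partner}: a light face $F'$ with $F\cdot F'=1$ that shares no heavy vertex with $F$.

Suppose first that $F$ crosses a light face $F'$ at a light vertex $v$. Corners of $F$ and $F'$ at any other vertex $u$ give a $4$-cycle through $F$, which must bound a face of $R$. By $(*)$, $u$ is light and these corners do not cross. Thus $F'$ is a partner.

Otherwise, $F$ crosses a heavy face $F_1$ at a light vertex $v$. Then $F$ contains no heavy vertex $y$, since $yFvF_1$ would be a short path. If $F$ had a second skew chord, it would cross a heavy face $F_2$ at a light vertex $u$. Then $F_1vFuF_2$ would be a short path, a short cycle, or a violation of $(*)$. So $F$ has exactly one crossing with the other curves. The sum of all the curves is null-homologous mod $2$, and therefore $F\cdot F=1$. Thus $F$ is its own partner. This proves the claim.

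Colour the heavy vertices red or blue at random. Select a face that has a partner if its own heavy vertices are red and those of its partner are blue. This happens with probability at least $2^{-\Delta-1}$. Consider the submatrix whose rows are the selected faces and whose columns are their partners. A row and a column share no heavy vertex, so each column has at most $\Delta^2+1$ non-zero entries. Each row is non-zero, and hence has a non-zero entry in one of at most $\gamma$ columns that form a basis. It follows that at most $2^{\Delta+1}(\Delta^2+1)\gamma$ faces of $\B\setminus\cl(H)$ have a skew chord at a light vertex.

Let $\B_1$ consist of the other faces of $\B\setminus\cl(H)$. Each of them has exactly one skew chord, which is at a heavy vertex. Let $\B_2=\B\setminus\B_1$, and let $D$ be the number of skew chords of $\B_2$. By (\ref{eq:H}), $|\B_2|=O(|\B|/\Delta)+O_\Delta(\gamma)$. A light vertex with a skew chord has at least two, all from $\B_2$. Apply Corollary \ref{cor:two} at the light vertices and (\ref{eq:euler}) at the heavy ones. This gives
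\[
D=O(|\B_2|+|H|+\gamma)=O(|\B|/\Delta)+O_\Delta(\gamma).
\]

Finally, cut the curves of $\B$ at their skew chords into $|\B_1|+D$ segments. At least $|\B|-\gamma$ faces of $\Pi'$ are not faces of $\Pi$, and they partition these segments. A segment from $\B_1$ cannot form such a face alone, since the chord joining its ends is skew. Hence $|\B|-\gamma\le|\B_1|/2+D\le|\B|/2+D$. For a large enough constant $\Delta$ this gives $|\B|=O(\gamma)$.
\end{proof}

\subsection{Safe faces, runs and fans}\label{sec:safe}

Let $\gamma=\gamma(\Pi)$, and let $\Pi^*$ be an optimal embedding. The objects defined here depend on $\Pi^*$ and are used only in the analysis.

For a vertex set $X$, call a face of $\Pi$ \emph{$X$-safe} if it is a cycle, is a face of $\Pi^*$, and has at most one corner at $X$. Let $\varphi(X)$ be the number of corners at $X$ of all other faces. By Theorem \ref{thm:flex} and Lemma \ref{lem:closure}, there are $O(|X|+\gamma)$ other faces. So (\ref{eq:euler}) gives $\varphi(X)\le\frac A2(|X|+\gamma)$ for an absolute constant $A$.

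Fix $X$ that maximizes $\varphi(X)-A|X|$, and call the $X$-safe faces \emph{safe}. All other walks and their corners are \emph{unsafe}. Comparison with the empty set gives $|X|\le\gamma$, so $\Pi$ has $O(\gamma)$ unsafe faces. For every vertex set $Y$ we have $\varphi(X\cup Y)-\varphi(X)\le A|Y|$. This implies:
\begin{itemize}
\item[(S1)] At most $A|Y|$ safe faces have two or more corners at $Y$.
\item[(S2)] A vertex outside $X$ has at most $A$ corners in faces that are unsafe or meet $X$.
\end{itemize}

A \emph{branch vertex} is a vertex with at least two unsafe corners. By Corollary \ref{cor:two}, there are $O(\gamma)$ unsafe corners at branch vertices. We divide the unsafe corners of $\Pi$ into \emph{runs}. Each corner at a branch vertex is a run by itself. The other runs are the maximal sequences of consecutive corners of a face at non-branch vertices. The \emph{support} of a run is its set of vertices.

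Let $v\in X$ have an unsafe corner. A \emph{fan} at $v$ is a maximal non-empty sequence of safe corners that are consecutive around $v$. Its \emph{support} consists of the vertices of the corresponding faces, other than $v$. This is a connected set in $G-X$. Each safe face belongs to at most one fan.

There are $O(\gamma)$ runs and fans. For a vertex set $S$, let $\rho(S)$ be the number of runs whose support meets $S$. Let $t(S)$ be the number of runs and fans whose support meets $S$.

\begin{lemma}\label{lem:runs}
The following statements hold.
\begin{itemize}
\item[(a)] For disjoint connected sets $S_1,\dots,S_q$ we have $\sum\rho(S_i)\le2q+O(\gamma)$. For disjoint paths $P_1,\dots,P_q$ we have $\sum t(P_i)\le4q+O(\gamma)$.
\item[(b)] Suppose that $G[S]$ has $q$ components. The safe faces meeting $S$ form at most $q+\rho(S)$ classes under the transitive closure of sharing an edge.
\item[(c)] Let $\C$ arise from the faces of $\Pi$ or of $\Pi^*$ by repeatedly splitting a closed walk in two at a repeated vertex. Then $\C$ contains the safe faces and has the same corners as $\Pi$ at every non-branch vertex. At most $\rho(S)$ of its unsafe walks meet $S$.
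\end{itemize}
\end{lemma}

\begin{proof}
(a) Place a node for each run in its face, and join it to its support. Contract each $S_i$. The incidences between runs and sets now form a simple bipartite graph in $\Sigma$, and Euler's formula gives the first bound. For fans, delete $X$, and place the node of a fan in the region formed by its faces. The paths break into at most $q+|X|$ subpaths, and the same argument applies.

(b) The safe corners at a vertex form blocks of consecutive corners, and each block lies in one class. A non-branch vertex has a single block, which contains a face through each of its edges. Hence a component without branch vertices gives one class. In any other component, every class contains a block at a branch vertex. There are at most $\rho(S)$ such blocks.

(c) Safe faces are cycles, so they are never split. The unsafe walks use exactly the remaining lanes. At most two of these end at a non-branch vertex, so the unsafe corner there is forced. Thus a run at non-branch vertices lies on a single walk of $\C$. At a branch vertex, $\C$ has as many unsafe corners as there are runs.
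\end{proof}

\section{Separators made of paths}

We need a balanced separator that meets few runs and fans, although we do not know where they are. The construction follows the proof of the separator theorem of Alon, Seymour and Thomas \cite{AST}, with Menger's theorem in place of distances. Related choices between almost disjoint paths and small cuts appear in \cite{FLMPPS,MPP}. The unknown weights are handled by the round-or-cut method \cite{CFLP}.

Let $J$ be a graph and let $\W$ be an indexed family of vertex sets. For $y\in[0,1]^{\W}$, let $t_y(S)$ be the sum of $y$ over the members of $\W$ that meet $S$. Call $y$ \emph{$k$-sparse} if
\begin{equation}\label{eq:sparse}
\sum_{i=1}^qt_y(P_i)\le k+4q\qquad\text{for all disjoint paths $P_1,\dots,P_q$ in $J$.}
\end{equation}

\begin{theorem}\label{thm:sep}
Let $J$ be connected and $K_h$-minor-free, let $k\ge\lambda\ge1$ be integers, and put $L=30h^2\lambda$. In time polynomial in $|J|$, $|\W|$, $h$ and $k$, one can compute a list of triples $(T,W,Z)$ of disjoint vertex sets with the following properties.
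\begin{itemize}
\item[(a)] For every triple, $J[T]$ has at most $L$ components, $|W|\le L$, and $|Z|\le2hk/\lambda$. Each component of $J-(T\cup W\cup Z)$ has at most $|V(J)|/2$ vertices.
\item[(b)] For every $k$-sparse $y$, some triple has $t_y(T)\le L$ and $t_y(Z)\le36hk/\lambda$.
\end{itemize}
\end{theorem}

\begin{proof}
We first give a procedure that, for a rational $y\in[0,1]^\W$, finds either a violated inequality (\ref{eq:sparse}) or a triple satisfying (a) and
\[
\Lambda_{T,Z}(y):=\frac{t_y(T)}{10h^2\lambda}+\frac{t_y(Z)}{12hk/\lambda}\le2.
\]
Whenever we use (\ref{eq:sparse}) below, the procedure checks that instance and returns it if it fails.

Give a vertex $v$ the capacity $c(v)=\max\{1,\lfloor t_y(v)\rfloor-4\}$, so that $t_y(v)\le6c(v)$. Call $v$ \emph{wide} if $c(v)\ge2$. By (\ref{eq:sparse}), the wide vertices have total capacity at most $k$. The \emph{cost} of a path is the number of its wide vertices plus the value of $t_y$ on the set of its other vertices. A path is \emph{cheap} if its cost is at most $10\lambda$. A single vertex is always cheap.

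Put $w=\lceil k/\lambda\rceil$. Between any two vertex sets in a subgraph of $J$, we can find a cheap path or a vertex cut of capacity less than $w$. Indeed, if there is no such cut, there are $w$ paths that use each $v$ at most $c(v)$ times. Deleting the wide vertices leaves at most $w+k\le2k$ disjoint subpaths. By (\ref{eq:sparse}), the total cost of the $w$ paths is at most $10k$, so one of them is cheap.

We maintain disjoint connected sets $C_1,\dots,C_p$, of which all but the last are pairwise adjacent. We also maintain a component $B$ of $J-\bigcup C_i$ that is \emph{large}, meaning that it has more than $|V(J)|/2$ vertices. The vertices of $C_i$ with a neighbour in $B$ lie in a set $S_i$, which is a union of cheap paths and one set of capacity at most $w$. Initially $p=0$ and $B=J$. In each round, first discard the sets $C_i$ that have no neighbour in $B$. Then choose $Y\subseteq B$ as follows.
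\begin{itemize}
\item If $C_1,\dots,C_p$ are pairwise adjacent, then $p\le h-2$, since they are all adjacent to $B$. Let $Y$ be any single vertex.
\item Otherwise $C_p$ is not adjacent to some $C_i$. Let $Y$ be a cheap path, or a cut of capacity less than $w$, between the neighbours of $C_p$ and those of $C_i$ in $B$.
\end{itemize}
Stop if $B-Y$ has no large component. Otherwise let $B'$ be that component. In the first case, set $C_{p+1}=S_{p+1}=Y$ and $B=B'$. In the second case, if $Y$ is a path, add it to $C_p$ and to $S_p$, and set $B=B'$. If $Y$ is a cut, then $B'$ has no neighbour in $C_j$ for some $j\in\{i,p\}$. Move from $B$ to $C_j$ every component of $B-B'$ that is adjacent to $C_j$. The rest of $B$ is connected, and its neighbours in $C_j$ lie in $Y$. So we may set $S_j=Y$.

The set $B$ shrinks in every round. There are never more than $h-1$ sets $C_i$, and each receives at most $h-1$ paths. When we stop, deleting $Y\cup\bigcup S_i$ leaves no large component. This set is a union of at most $h^2$ cheap paths and at most $h$ cuts. Let $W$ be the set of wide vertices on the paths, $T$ the set of other vertices on the paths, and $Z$ the rest. Then $|W|\le10h^2\lambda$, $t_y(T)\le10h^2\lambda$, and $J[T]$ has at most $11h^2\lambda$ components. The capacity of $Z$ is at most $hw\le2hk/\lambda$. This is the required triple.

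Now consider the polytope in $[0,1]^\W$ defined by (\ref{eq:sparse}) and by $\Lambda_{T,Z}(y)\ge3$ for all triples satisfying (a). The procedure is a separation oracle that rejects every point. The inequalities have polynomial encoding length, so the ellipsoid method \cite{GLS} reports that the polytope is empty after polynomially many calls. The inequalities returned in these calls already define an empty subset of $[0,1]^\W$, because the same run is valid for that subsystem. Output the triples that were returned. Every $k$-sparse $y$ has $\Lambda_{T,Z}(y)<3$ for one of them, which gives (b).
\end{proof}

\section{Algorithms and analysis}

By Lemma \ref{lem:reduce}, we may assume that $G$ is reduced and $K_h$-minor-free. Let $\Pi$ be the current embedding and $\gamma=\gamma(\Pi)$. We use the notation of Section \ref{sec:safe}.

\subsection{Orientable genus}

We work in the orientable mode. For a large absolute constant $c$, put
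\[
d=\lfloor\log_2n\rfloor+1,\qquad\lambda=\lceil chd/\varepsilon\rceil,\qquad L=30h^2\lambda,\qquad k_0=\lambda dL^2.
\]
Let $\W$ contain the support of every possible run and fan, that is, one set for each interval of corners along a face of $\Pi$ or around a vertex. This family has polynomial size and is known to the algorithm. Moreover, $t=t_y$ for an unknown $0$--$1$ vector $y$.

The algorithm finds the best \emph{plan}. A plan is a rooted tree. Each node has a connected vertex set $U$, and inherits a set $\overline W$ of \emph{terminals} and a packing $\F$ of \emph{frozen} faces of $\Pi$. At the root, $U=V(G)$ and $\overline W=\F=\emptyset$. Each node passes to its parent some open walks with distinct ends in $\overline W$.

A \emph{selection at} $S\subseteq U$ is made as follows. Exclude at most $k_0$ of the faces of $\Pi$ that meet $S$. The others must form at most $2k_0$ classes in the sense of Lemma \ref{lem:runs}(b). Direct them so that they form a packing; there are at most two ways to do this for each class. Select those that are not in $\F$ and have at most one corner outside $U$. Together with $\F$, they must form a packing.

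\medskip
{\sc Inner nodes.} Choose an integer $k>k_0$, with $k=O(n^2)$, and a triple $(T,W,Z)$ from the list of Theorem \ref{thm:sep} for $G[U]$. Make a selection at $T$, and freeze the selected faces. The children are the components of $G[U]-(T\cup W\cup Z)$. They inherit $\overline W\cup W$ and the enlarged $\F$.

Collect the open walks passed up by the children. Add, as a walk of length one, every lane between $W$ and $\overline W\cup W$ that no frozen face uses. These walks may be concatenated two at a time, or discarded. A walk whose ends coincide becomes closed. The remaining open walks must have their ends in $\overline W$, and are passed up. The \emph{penalty} of the node is $8dL^2$.

\medskip
{\sc Leaves.} Make a selection at $U$, and call the selected faces \emph{kept}. Choose at most $3k_0$ subwalks of faces of $\Pi$, in either direction, and concatenate them into \emph{new walks}. A new walk is either closed with at most one corner outside $U$, or open with distinct ends in $\overline W$ and a non-empty interior in $U$. The open ones are passed up. The kept faces, the new walks and $\F$ must form a packing.

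For $v\notin U$, consider the link of $v$ formed by the kept faces and the closed new walks. A component of it is \emph{saturated} if it contains a corner of a new walk, and all its nodes have degree $2$ once the corners of $\F$ are added. The \emph{penalty} of the leaf is the number of blossoms of its packing at vertices of $U$, plus the number of saturated components at all other vertices.

\medskip
The \emph{value} of a plan is the total number of closed walks that it produces (frozen, kept, new, or formed at inner nodes), minus the penalties.

\begin{lemma}\label{lem:dp}
A plan of maximum value can be found in time $n^{O(dk_0)}$. From any plan, one can compute an embedding whose number of faces is at least the value of the plan.
\end{lemma}

\begin{proof}
The tree has at most $d$ levels, so $|\overline W|\le dL$. For given $(U,\overline W,\F)$, compute a table recursively. It is indexed by the numbers of open walks of each type that are passed up, and it stores a best plan for each index. It has $n^{O(d^2L^2)}$ entries. Apart from the concatenations at inner nodes, a node has $n^{O(k_0)}$ choices. For each choice the children are independent, and their tables are combined one at a time. The possible concatenations and discards depend only on the index, and each of them lowers the number of open walks. So they are handled by a longest path computation on the indices. This gives the time bound.

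Every walk selected or chosen at a node uses only edges incident with its set $U$. No edge is incident with the sets of two incomparable nodes. An edge between two terminals is offered once, and is not used further down. Hence all the walks form a packing, and no face of $\Pi$ is selected twice.

The open walks created at leaves, and those of length one, join terminals chosen on a common root path. So they have at most $2dL^2$ types per inner node. Redo all the concatenations at once by Lemma \ref{lem:assembly}. The penalties of the inner nodes pay for the blossoms that contain a corner created in this way.

Consider any other blossom, at a vertex $v$. Corners of distinct faces of $\Pi$ cannot form a blossom, so it contains a corner of a new walk of some leaf $U$. The edges incident with $U$ are used only by this leaf and by its packing $\F$. Thus the leaf pays for the blossom if $v\in U$, and the blossom contains a saturated component of the leaf if $v\notin U$. Lemma \ref{lem:blossom} completes the proof.
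\end{proof}

\begin{lemma}\label{lem:good}
Some plan has value at least $f(\Pi^*)-\varepsilon\gamma/2$.
\end{lemma}

\begin{proof}
\emph{The tree.} For a connected set $U$, put
\[
k(U)=\rho(U)+\max\sum_i\bigl(t(P_i)-4\bigr),
\]
where the maximum is over all families of disjoint paths in $G[U]$. Then $y$ is $k(U)$-sparse in $G[U]$. Make $U$ a leaf if $k(U)\le k_0$. Otherwise use $k=k(U)$ and a triple given by Theorem \ref{thm:sep}(b). In every selection, exclude exactly the unsafe faces, and direct the safe ones as in $\Pi^*$. Lemma \ref{lem:runs}(b) and (c) show that this is allowed.

If a level has $q$ inner nodes, then Lemma \ref{lem:runs}(a) gives $4q\le\sum k(U)\le2q+O(\gamma)$ for them. Hence the sum of $k(U)$ over all inner nodes is $O(d\gamma)$. At an inner node $dL^2\le k(U)/\lambda$. Therefore
\begin{equation}\label{eq:loss}
\Theta:=\sum_{\text{inner nodes}}\bigl(t(T)+t(Z)+|W|+|Z|+dL^2\bigr)=O(hd\gamma/\lambda).
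\end{equation}
Let $T^*,W^*,Z^*$ be the unions of the sets $T,W,Z$ over all inner nodes.

\emph{The walks.} Start from the faces of $\Pi^*$. While some walk passes twice through a vertex of $W^*$, split it there. Suppose that this takes $s$ steps. We obtain a family $\C$ of $f(\Pi^*)+s$ closed walks. Each step adds at most one cycle to a link, so the links at $W^*$ have at most $|W^*|+s$ cycles in total.

Consider a safe face with at most one corner at $W^*\cup Z^*$, and follow it down from the root. At an inner node, either it meets $T$ and is frozen, or all its corners outside $W^*\cup Z^*$ lie in one child. So it is eventually frozen or kept. By (S1), we lose $O(\Theta)$ safe faces.

Discard the unsafe walks of $\C$ that meet $T^*\cup Z^*$. By Lemma \ref{lem:runs}(c), there are at most $\Theta$ of them. Call the other unsafe walks \emph{retained}. At a leaf $U$, the closed new walks are the retained walks with at most one corner outside $U$. The open new walks are the maximal subwalks of the other retained walks that have a non-empty interior in $U$. Their ends are distinct vertices of $\overline W$.

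Cut these new walks at the branch vertices. By Lemma \ref{lem:runs}(c), every piece is a subwalk of a face of $\Pi$. A piece either ends at a branch vertex of $U$, or follows a run meeting $U$ that is cut only at terminals. A non-branch terminal cuts only one run. So there are at most $2\rho(U)+|\overline W|\le3k_0$ pieces, as required.

At each inner node $U$, concatenate along the retained walks and discard the other lanes. By induction, the retained walks with at most one corner outside $U$ are then complete. Of the other retained walks, the maximal subwalks with a non-empty interior in $U$ are passed up. Thus the plan produces all the retained walks, and so it has at least $f(\Pi^*)+s-O(\Theta)$ closed walks.

\emph{The penalties.} The inner nodes contribute $O(\Theta)$. There are no blossoms inside the leaves, where all corners are those of $\Pi^*$. A saturated component lies at a vertex $v\in W^*$ and contains an unsafe corner. At most $|W^*|+s$ such components are cycles. By (S2), at most $A|W^*|$ of them lie at vertices outside $X$.

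Each remaining one is a path at a vertex $v\in X$, with a frozen corner at each end. Orient the cycles of the link of $v$ in $\C$. The corners of a fan are still consecutive in this link. Assign to the path the fan that contains the frozen corner following it. The path contains the unsafe corner just before this fan, so the assignment is injective. The support of the fan meets $T^*$, since the fan contains a frozen face. Hence there are at most $t(T^*)\le\Theta$ such paths.

The total penalty is at most $s+O(\Theta)$, so the value is at least $f(\Pi^*)-O(\Theta)$. The lemma follows from (\ref{eq:loss}) if $c$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from any orientable embedding $\Pi$. Replace it by the embedding of Lemma \ref{lem:dp} as long as this increases the number of faces. After $O(n^2)$ rounds this fails. Lemma \ref{lem:good} then gives $\gamma\le\opt(G)+\varepsilon\gamma/2$, and so $\gamma\le(1+\varepsilon)\opt(G)$. Finally, $dk_0=O(h^7\varepsilon^{-3}\log^5n)$.
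\end{proof}

\subsection{Non-orientable genus}

We now work in the free mode. A \emph{cover} is a packing of closed walks that uses every lane. Its value $\val$ is the number of walks, minus the number of link cycles, plus $n$. For the faces of an embedding, this is the number of faces.

Re-pairing two corners from different cycles of a link merges these cycles and loses at most one walk. Hence a cover $\C$ yields an embedding with at least $\val(\C)$ faces. In the other direction, splitting a walk at a repeated vertex does not decrease the value. Hence an embedding yields a \emph{simple} cover, in which no walk repeats a vertex. A \emph{move of size} $M$ removes at most $M$ corners of a cover, and pairs the free lane ends at each vertex in any way. For a constant $M=M(h,\varepsilon)$, the algorithm is as follows.

\medskip
{\sc Step 1.} Split the faces of $\Pi$ to obtain a simple cover $\C_0$.

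{\sc Step 2.} If $\C_0$, or a cover obtained from it by a move of size $M$, has value greater than $f(\Pi)$, convert that cover into a new embedding $\Pi$ and return to Step 1.
\medskip

This takes polynomial time. At the end $\val(\C_0)=f(\Pi)$, and no move improves $\C_0$. For $M\ge78$ this has two consequences.
\begin{itemize}
\item[(L1)] At most $25$ walks of $\C_0$ contain any three given vertices.
\item[(L2)] For $u\ne v$, the corners at $u$ of the walks that contain $v$ lie in at most four link cycles.
\end{itemize}
If (L1) fails, cut $26$ walks at the three vertices. Lemma \ref{lem:assembly} pairs the pieces into $39$ closed walks, creating at most $12$ link cycles. If (L2) fails, take five walks whose corners lie in distinct cycles, and cut them at $u$ and $v$. This destroys five link cycles, and Lemma \ref{lem:assembly} restores five walks while creating at most four. Both moves would improve $\C_0$.

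Let $\C^*$ be a simple cover obtained from $\Pi^*$. Cut the unsafe faces of $\Pi$ at the branch vertices and at $X$. Call the resulting $O(\gamma)$ open walks \emph{strands}. By Lemma \ref{lem:runs}(c), $\C_0$ and $\C^*$ differ only in how they pair the ends of strands. Two strand ends at a vertex are \emph{tied} if they lie on the same edge, or if their edges are joined in the link by a path of safe corners. The ties form a perfect matching of the strand ends. A link cycle through a strand end alternates between ties and corners that join strands.

\begin{lemma}\label{lem:groups}
For all $h$ and $\delta>0$ there are $\tau$ and $r$ for which the following holds. There are a set $\D$ of $O(\delta\gamma)$ \emph{deleted} strands, a set $W\subseteq X$, a rooted forest on $W$ with at most $\tau$ vertices on each root path, and a partition of the other strands into \emph{groups}, such that:
\begin{itemize}
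\item[(a)] two undeleted strands that are tied, or end at a common vertex outside $W$, are in the same group;
\item[(b)] the vertices of $W$ at which the strands of a group end lie on one root path;
\item[(c)] a group has at most $2r$ strands, and each of their ends outside $W$ carries at most $r$ strand ends;
\item[(d)] $|W|$ plus the number of groups is at most $\delta\gamma/\tau^2+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Subdivide the edges with both ends in $X$. Since $h\ge5$, this creates no $K_h$ minor. The \emph{region} of a strand is the set of its vertices outside $X$, and the region of a fan is its support. Regions are connected and non-empty. By (S2), each vertex lies in at most $2A$ of them.

The intersection graph of the regions has $O(\gamma)$ edges. To see this, place a node for each region in $\Sigma$ as in Lemma \ref{lem:runs}(a), and join it to the vertices of the region without crossings. Let each vertex in two or more regions choose a random pair of them. The chosen pairs form a graph embedded in $\Sigma$ on $O(\gamma)$ nodes, so there are $O(\gamma)$ distinct ones. Each intersecting pair is chosen with probability at least $1/(2A^2)$, which proves the bound.

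Remove the nodes of the intersection graph whose degree exceeds a large constant, and apply Theorem \ref{thm:rig} recursively to the rest. After at most $\delta\gamma$ nodes have been removed in total, every component has at most $r_1=r_1(h,\delta)$ nodes. Call these components \emph{clusters}. Delete the removed strands, and for each removed fan delete the two strands that it ties. The remaining strands are now in the same cluster if they are tied or share an end outside $X$.

Let $J$ be the bipartite graph in which a cluster is adjacent to the vertices of $X$ where its strands end. The clusters occupy disjoint connected sets, so $J$ is $K_h$-minor-free. Weight a cluster by its number of strands, and a vertex by its number of strand ends. The total weight is $O(\gamma)$. By Theorem \ref{thm:td}, we can remove nodes of total weight at most $\delta\gamma$ so that the rest has treedepth at most $\tau=\tau(h,\delta)$. Delete all strands that belong to or end at a removed node.

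In a forest witnessing the treedepth, call a node \emph{big} if its subtree has weight greater than $r$, where $r\ge2A$. There are $O(\tau\gamma/r)$ big nodes. Delete the strands of the big clusters. Let $W$ be the set of big vertices, with the inherited ancestor relation. Among the maximal subtrees without big nodes, merge those with the same parent, and likewise those with no parent, into groups of weight between $r$ and $2r$. At most one lighter group is needed for each parent, and one for the roots. Then (a)--(c) hold, and there are $O(\tau\gamma/r)+1$ groups. If $r$ is large in terms of $r_1,\tau,\delta$, then (d) holds and the big clusters contain at most $\delta\gamma$ strands.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ptas}]
Apply Lemma \ref{lem:groups} with $\delta$ a small constant multiple of $\varepsilon$, and let $M=78+4r^2$. Let $\C$ be $\C_0$ or $\C^*$, and let $Q$ be a group.

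A corner of $\C$ that joins two strands of $Q$ at a vertex outside $W$ is \emph{inner}. The inner corners combine the strands of $Q$ into closed walks and paths. A path with an end outside $W$ is \emph{broken}. It is followed there by a deleted strand, so there are at most $2|\D|$ broken paths over all groups. A path with both ends at the same vertex of $W$ is a whole walk of $\C$, because $\C$ is simple. We count it as closed, and call its closing corner inner too. The remaining paths have distinct ends in $W$, and we call them \emph{arcs}. Put
\[
u_Q(\C)=\#\{\text{closed walks}\}+\tfrac12\#\{\text{arcs}\}-\#\{\text{link cycles made of inner corners and ties}\},
\]
where each count refers to $Q$. Let $c_0$ be the contribution to $\val$ of $n$ and of the walks and link cycles that involve no strand. It is the same for both covers. A walk made of undeleted strands is either counted as closed or contains at least two arcs. Hence
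\begin{equation}\label{eq:upper}
\val(\C^*)\le c_0+\sum_Qu_Q(\C^*)+|\D|.
\end{equation}

Next we show that
\begin{equation}\label{eq:lower}
\val(\C_0)\ge c_0+\sum_Qu_Q(\C_0)-O(|\D|+\tau^2|W|).
\end{equation}
We must count the arcs that are not in a walk made of two arcs, and the link cycles in which two strands are joined by a corner that is not inner. There are $O(|\D|)$ arcs next to a broken path or a deleted strand. Take any other arc that is not in a walk made of two arcs. Let its ends be $u$ and $v$, where $v$ is a descendant of $u$. The next arc at $v$ leads to a third vertex $z$, and $u,v,z$ lie on one root path by Lemma \ref{lem:groups}(b). There are at most $\tau^2|W|$ such triples, and by (L1) each accounts for at most $75$ arcs. As for corners that are not inner, $O(|\D|)$ of them involve a deleted strand or a broken path. The others lie at ends of arcs, so by (L2) they lie in at most $8\tau|W|$ link cycles. This proves (\ref{eq:lower}).

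Finally we compare the two covers on one group $Q$. Let $d_Q$ count the ends of deleted strands that are tied to a strand of $Q$, or lie at a vertex outside $W$ where a strand of $Q$ ends. Then $\sum d_Q\le2|\D|$. Make the following move on $\C_0$.

Remove every corner that involves an end of a strand of $Q$. Also remove every corner between strands at a vertex outside $W$ where a strand of $Q$ ends. This destroys the closed walks and the link cycles counted in $u_Q(\C_0)$. Apart from at most $d_Q$ exceptions, each other destroyed walk is cut only along arcs of $Q$. If it contains exactly one such arc, the rest of it is an open walk of the same type, which we call a \emph{remnant}. Thus the number of destroyed walks is at most
\[
\#\{\text{closed walks}\}+\tfrac12\#\{\text{arcs}\}+\tfrac12\#\{\text{remnants}\}+d_Q.
\]

Now insert the inner corners of $Q$ from $\C^*$. This creates the closed walks, arcs and link cycles counted in $u_Q(\C^*)$. Any further link cycle that it creates uses a tie to a deleted strand, so there are at most $d_Q$ of these. The new arcs and the remnants have at most $\tau^2$ types. Pair walks of equal type into closed walks by Lemma \ref{lem:assembly}. At most $\tau^2$ walks stay unpaired, and at most $4\tau^2$ link cycles arise. At most $\tau+d_Q$ vertices still have free lane ends. At each of them, pair these ends so as to form one link cycle.

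The move has size at most $M$, so it does not increase the value. Therefore
\[
u_Q(\C^*)-u_Q(\C_0)\le6\tau^2+3d_Q.
\]
Sum over $Q$, and use (\ref{eq:upper}), (\ref{eq:lower}) and Lemma \ref{lem:groups}(d). We obtain
\[
\gamma-\eg(G)\le\val(\C^*)-\val(\C_0)=O(\delta\gamma+\tau^2).
\]
Hence $\gamma\le(1+\varepsilon)\eg(G)$, unless $\gamma$ is below a constant depending on $h$ and $\varepsilon$. In that case we compute an optimal embedding by the algorithm of \cite{Mo99}.

For the non-orientable genus, run this algorithm on the original graph with $\varepsilon/2$, and add a crosscap if the resulting surface is orientable. The result has Euler genus at most $(1+\varepsilon/2)\ng(G)+1$. This suffices when $\ng(G)\ge2/\varepsilon$, and smaller values are again found exactly by \cite{Mo99}.
\end{proof}

\end{document}
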